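\documentclass[11pt,a4paper]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{setting}[theorem]{Setting}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\ed}{\operatorname{ed}}
\newcommand{\PGL}{\operatorname{PGL}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\lcm}{\operatorname{lcm}}
\newcommand{\St}{\mathrm{St}}

\begin{document}

\title{The essential dimension of curve counting problems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass{Primary 14N10, 12F10; Secondary 14T90, 14H50.}
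\keywords{Essential dimension, Severi degrees, Steiner's conic problem, floor diagrams}

\begin{abstract}
The essential dimension of an enumerative problem is the least number of variables of an algebraic function from which its solutions can be recovered rationally. We show that it equals $17$ for the $3264$ conics tangent to five conics, and $6d-10$ for the rational plane curves of degree $d\ge 4$ through $3d-1$ points. More generally, it equals $6d+2g-10$ for plane curves of degree $d\ge4$ and genus $g\le\binom{d-5}{2}$ through points. In each case this is the number of moduli of the problem. For rational curves, an accessory irrationality that saves even one variable must have degree divisible by $\lcm(1,\dots,d-2)$.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

We determine how many parameters are needed to solve two classical problems of enumerative geometry. Steiner's problem asks for the smooth conics tangent to five general conics in the complex projective plane, of which there are $3264$. The second problem asks for the irreducible plane curves of degree $d$ and geometric genus $g$ through $3d-1+g$ general points. Their number was found by Kontsevich for $g=0$ \cite{KM}, and by Caporaso and Harris for every $g$ \cite{CH}.

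The solutions of such a problem form an étale algebra $A$ over the field $K$ of rational functions in the data. Its \emph{essential dimension} $\ed(A)$, introduced by Buhler and Reichstein \cite{BR}, is the least transcendence degree over $\C$ of a subfield of $K$ over which $A$ is defined. Equivalently, it is the least number of independent coefficients in an equation for the solutions, after all Tschirnhaus transformations have been allowed. For the general quintic, this number is $2$ by work of Hermite, Kronecker and Klein. In the classical language, a finite extension of $K$ made before simplifying the equation is an \emph{accessory irrationality}.

Harris \cite{Har} studied which enumerative problems are solvable by radicals, and showed that the Galois group of Steiner's problem is the full symmetric group. Farb and Wolfson \cite{FW} proposed to go further and count the parameters in a formula for the solutions. They use essential dimension for formulas in one step, and resolvent degree for formulas in several steps. Their three opening examples \cite[Section 1.3]{FW} are the $27$ lines on a cubic surface, the $28$ bitangents of a quartic, and the $3264$ conics. The first two can be described by congruence covers of locally symmetric varieties. Exact values of essential dimension are known for many congruence covers \cite{FKW,BF} and isogenies \cite{KZ}. To our knowledge, the value was known neither for Steiner's problem nor for Kontsevich's.

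Denote by $A_{\St}$ and $A_{d,g}$ the étale algebras of our two problems. Both problems are invariant under $\PGL_3$, which removes $8$ parameters. We prove that no further parameter can be removed.

\begin{theorem}\label{thm:steiner}
One has $\ed(A_{\St})=17$. If $K'/K$ is a finite extension and $\ed(A_{\St}\otimes K')\le 17-k$ with $k\ge 0$, then $2^k$ divides $[K':K]$.
\end{theorem}

Throughout the paper, we set $\binom a2=0$ for every integer $a<2$.

\begin{theorem}\label{thm:severi}
Let $d\ge4$ and $0\le g\le\binom{d-5}2$. Then
\[
\ed(A_{d,g})=2(3d-1+g)-8=6d+2g-10 .
\]
More precisely, let $W$ be the largest integer such that $W\le d-2$ and $g\le\binom{d-W-3}{2}$. If $K'/K$ is a finite extension and $\ed(A_{d,g}\otimes K')\le 6d+2g-10-k$ with $k\ge0$, then $\lcm(1,\dots,W)^k$ divides $[K':K]$.
\end{theorem}

For instance, the $620$ rational quartics through $11$ points require an algebraic function of $14$ variables. For rational curves $W=d-2$, so the degree of an accessory irrationality that is of any help grows exponentially with $d$. The hypothesis on $g$ leaves out $O(d)$ of the roughly $d^2/2$ possible genera. We do not claim that it is optimal, but some hypothesis is needed, since in maximal genus there is a single solution and $\ed(A_{d,g})=0$. Our results give no lower bound on resolvent degree.

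\medskip
The method can be seen on the conics through three points $p_1,p_2,p_3$ and tangent to two lines $\ell=0$ and $\ell'=0$. They are the conics
\begin{equation}\label{eq:chord}
\ell\ell'=q^2,\qquad\text{with $q$ linear and }q(p_i)=\pm\sqrt{\ell(p_i)\ell'(p_i)} .
\end{equation}
This problem has two moduli, and finding its four solutions amounts to extracting two square roots. There is a degeneration of the data at which these roots ramify independently, so that the local monodromy group is $(\Z/2\Z)^2$. An algebraic function of one variable has cyclic local monodromy, hence two variables are needed.

This kind of obstruction is well known. It is the fixed point method of Reichstein and Youssin \cite{RY}, see also \cite{GR,BF}, and it is close to Serre's use of multiquadratic algebras to detect invariants of étale algebras \cite{GMS}. The work lies in finding one degeneration at which \emph{all} the moduli ramify. For Steiner's problem, we let each conic degenerate to a flag, as was done to make all $3264$ conics real \cite{RTV}. This yields ten square roots, and \eqref{eq:chord} yields seven more.

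For curves through points, we use tropical geometry. An edge of weight $w$ in a tropical curve forces the extraction of a $w$-th root. This is visible in the proofs of the correspondence theorem \cite{Mik,Shu,NS,Tyo}, and it is used for arithmetic counts in \cite{JPP}. We construct the tropical curves we need from the floor diagrams of Brugallé and Mikhalkin \cite{BM}. Their vertically stretched configurations are not sufficient, because the heights of the first and last few points have no influence on the edges of weight $w$. We therefore replace both ends of such a configuration by clusters. This produces a local monodromy group with quotient $(\Z/w\Z)^{6d+2g-10}$ for every $w\le W$.

\subsection*{Plan of the paper}
Section~\ref{sec:ed} contains the upper bound, and the lower bound by local monodromy groups. Section~\ref{sec:trop} relates monodromy to the edge lengths of tropical curves. Theorem~\ref{thm:severi} is proved in Section~\ref{sec:severi}. Theorem~\ref{thm:steiner} is proved in Section~\ref{sec:steiner}, which depends only on Section~\ref{sec:ed}.

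\section{Essential dimension and local monodromy}\label{sec:ed}

\subsection{Essential dimension of étale algebras}
All fields contain $\C$, and all field embeddings are $\C$-linear.

\begin{definition}
An étale $K$-algebra $A$ is \emph{defined over} a subfield $K_0\subset K$ if $A\cong A_0\otimes_{K_0}K$ for some étale $K_0$-algebra $A_0$. The \emph{essential dimension} $\ed(A)$ is the least transcendence degree over $\C$ of such a subfield.
\end{definition}

Let $B$ be $(\P^5)^5$ for Steiner's problem, and $(\P^2)^n$ with $n=3d-1+g$ for curves through points. There is a dense $\PGL_3$-invariant open set $U\subset B$ over which the pairs consisting of data and a solution form a finite étale equivariant cover $Y\to U$. The algebra $A_{\St}$, respectively $A_{d,g}$, is the generic fiber of this cover, over $K=\C(B)$.

\begin{lemma}\label{lem:upper}
One has $\ed(A_{\St})\le17$, and $\ed(A_{d,g})\le 2n-8$ if $n\ge4$.
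\end{lemma}

\begin{proof}
Four general points have trivial stabilizer in $\PGL_3$, and so do three general conics. After shrinking, $U$ is therefore a $\PGL_3$-torsor over a variety of dimension $\dim B-8$. The equivariant cover $Y$ descends to this variety.
\end{proof}

\subsection{Local monodromy groups}
Write $F_m=\C((s_1))\cdots((s_m))$. This field has a henselian valuation $v$ with value group $\Z^m$ and residue field $\C$.

\begin{definition}
A \emph{local monodromy group} of an étale $K$-algebra $A$ is the Galois group of the splitting field of $A\otimes_KF_m$, for some $m$ and some embedding $K\subset F_m$.
\end{definition}

The following is a version of the fixed point method \cite{RY,GR} which keeps track of accessory irrationalities.

\begin{proposition}\label{prop:lower}
Suppose that a local monodromy group $I$ of $A$ surjects onto $(\Z/w\Z)^r$. If $K'/K$ is finite and $\ed(A\otimes K')\le r-k$ with $k\ge 0$, then $w^k$ divides $[K':K]$. In particular $\ed(A)\ge r$ when $w\ge2$.
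\end{proposition}

\begin{proof}
The algebra $K'\otimes_KF_m$ is a product of fields whose degrees over $F_m$ add up to $[K':K]$. Let $F'$ be one of them. It suffices to show that $w^k$ divides $[F':F_m]$. The Galois group $I'$ of the splitting field of $A\otimes F'$ is a subgroup of $I$ whose index divides $[F':F_m]$.

Write $A\otimes K'=A_0\otimes_{K_0}K'$, with $K_0$ of transcendence degree at most $r-k$. Let $L_0$ be the splitting field of $A_0$ in an algebraic closure of $F'$, to which $v$ extends uniquely. The group $I'$ acts faithfully on $L_0$. It preserves $v$ and acts trivially on the residue field $\C$. Hence, for $\tau\in I'$ and $a\in L_0^*$, the residue of $\tau(a)/a$ depends only on $\tau$ and $v(a)$. This defines a homomorphism
\[
I'\longrightarrow\Hom(v(L_0^*),\C^*).
\]
It is injective. Indeed, an element $\tau\ne1$ is a $\C$-linear automorphism of $L_0$ of finite order, so it has an eigenvector with eigenvalue different from $1$.

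The group $v(L_0^*)$ is free of finite rank, since $L_0$ lies in a finite extension of $F_m$. Its rank is at most $r-k$, since elements with linearly independent valuations are algebraically independent over $\C$. Thus $I'$ is a finite subgroup of $(\C^*)^{r-k}$, and it is generated by $r-k$ elements. Its image in $(\Z/w\Z)^r$ has order dividing $w^{r-k}$. Therefore $w^k$ divides $[I:I']$, and so it divides $[F':F_m]$.
\end{proof}

\subsection{Covers of tori}
Local monodromy groups can be tested on one-parameter degenerations. Let $U\subset(\C^*)^m$ be a dense open set, and let $Y\to U$ be a finite étale cover with generic fiber $A$. We call $\gamma\in\Z^m$ \emph{split} if the point $t^{-\gamma}=(t^{-\gamma_1},\dots,t^{-\gamma_m})$ lies in $U(\C((t)))$, and all the points of $Y$ above it are defined over $\C((t))$.

\begin{lemma}\label{lem:torus}
Let $\sigma\subset\R^m$ be a non-empty open cone, and let $\lambda_1,\dots,\lambda_r$ be part of a basis of $\Hom(\Z^m,\Z)$. Suppose that $w$ divides $\lambda_i(\gamma)$ for every $i$ and every split $\gamma\in\sigma$. Then a local monodromy group of $A$ surjects onto $(\Z/w\Z)^r$.
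\end{lemma}

\begin{proof}
Let $\Delta\neq0$ be a Laurent polynomial vanishing outside $U$. Shrinking $\sigma$, we may assume that it is convex, and that one fixed monomial of $\Delta$ has smaller order at $t^{-\gamma}$ than all the others, for every $\gamma\in\sigma\cap\Z^m$. Choose a basis of $\Z^m$ contained in $\sigma$, and use it from now on to write elements of $\Z^m$. Let $s_1,\dots,s_m$ be the monomial coordinates on the torus such that $s_i(t^{-\gamma})=t^{\gamma_i}$ in this basis. Then $\Delta$ is the product of a monomial and a unit of $\C[[s_1,\dots,s_m]]$.

It follows that $Y$ pulls back to an étale cover of $\C[[s_1,\dots,s_m]][(s_1\cdots s_m)^{-1}]$. By Abhyankar's lemma \cite[Exposé XIII, Section 5]{SGA1}, this cover is split by adjoining the $s_i^{1/N}$ for some $N$. It is thus given by a permutation representation $\mu$ of $\Z^m$ which is trivial on $N\Z^m$. The image of $\mu$ is the Galois group of the splitting field of $A\otimes F_m$.

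If $\gamma$ has positive coordinates, then $\gamma\in\sigma$, and the pullback of the cover along $s_i=t^{\gamma_i}$ has monodromy $\mu(\gamma)$. Every element of $\ker\mu$ is congruent modulo $Nw$ to such a $\gamma$, which is then split. Hence $(\lambda_1,\dots,\lambda_r)$ vanishes modulo $w$ on $\ker\mu$, and induces a surjection from the image of $\mu$ onto $(\Z/w\Z)^r$.
\end{proof}

\section{Tropical curves and monodromy}\label{sec:trop}

\subsection{The correspondence theorem}
A \emph{tropical curve} is a connected metric graph $\Gamma$, with some unbounded edges called \emph{ends}, together with a continuous map $h\colon\Gamma\to\R^2$. The map $h$ is affine with derivative in $\Z^2$ on each edge, and the outgoing derivatives add up to zero at each vertex. The \emph{weight} of an edge is the divisibility of the derivative. Thus a vertical segment of weight $w$ and of length $\ell$ in $\Gamma$ has an image of height $w\ell$. The \emph{genus} is the first Betti number of $\Gamma$. The curve has \emph{degree} $d$ if it has $d$ ends with each of the derivatives $(-1,0)$, $(0,-1)$, $(1,1)$, and no others.

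Let $C$ be an irreducible plane curve over the field of Puiseux series, passing through points $P_1,\dots,P_n$ of the torus. Mark its normalization at the preimages of the $P_i$ and of the coordinate lines, and take the stable model. The \emph{tropicalization} of $C$ is the dual graph of the special fiber. It has an end for each point above a coordinate line, and an edge of length $\ell$ for each node with local equation $ab=t^\ell$. The map $h$ is given by minus the valuations of the two coordinates.

We identify $\gamma\in\R^{2n}$ with a configuration of $n$ points in $\R^2$. For $\gamma\in\Z^{2n}$, we view $t^{-\gamma}$ as a configuration of $n$ points in $\P^2$. We use Mikhalkin's correspondence theorem \cite{Mik} in the following form. See \cite{Mik,GM} for the first part, and \cite{Shu,NS,Tyo} for the second part over Puiseux series.

\begin{theorem}\label{thm:corr}
Let $n=3d-1+g$. There is a finite union $H$ of hyperplanes in $\R^{2n}$ such that the following hold for every $\gamma\in\Z^{2n}\setminus H$ and every tropical curve $(\Gamma,h)$ of degree $d$ and genus $g$ through $\gamma$.
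\begin{enumerate}
\item The graph $\Gamma$ is trivalent, the map $h$ is injective outside a finite set, and each point of $\gamma$ has a single preimage, which is interior to an edge.
\item Once subdivided at these $n$ preimages, $(\Gamma,h)$ is the tropicalization of an irreducible curve of degree $d$ and geometric genus $g$ through $t^{-\gamma}$.
\end{enumerate}
\end{theorem}

\subsection{Integrality of edge lengths}
We restrict the cover defining $A_{d,g}$ to the torus $(\C^*)^{2n}\subset(\P^2)^n$, so that we may speak of split elements of $\Z^{2n}$.

\begin{lemma}\label{lem:integral}
In the situation of Theorem~\ref{thm:corr}, suppose that $\gamma$ is split. Then all bounded edges of the subdivided graph $\Gamma$ have integer length.
\end{lemma}

\begin{proof}
Let $C$ be a curve through $t^{-\gamma}$ with tropicalization $(\Gamma,h)$. It is defined over $\C((t))$ because $\gamma$ is split. Its stable model is defined over $\C[[t^{1/N}]]$ for some $N$. By uniqueness of the stable model, the automorphism $\tau\colon t^{1/N}\mapsto e^{2\pi i/N}t^{1/N}$ acts on it.

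The induced automorphism of $\Gamma$ commutes with $h$. It is the identity, since $h$ is injective outside a finite set. As $\Gamma$ has genus $g$, each component of the special fiber is a projective line, with exactly three special points. These points are fixed by $\tau$, so $\tau$ acts trivially on the special fiber.

Consider a node with local equation $ab=t^\ell$. The functions $a$ and $\tau(a)$ have the same divisor in the completed local ring, which is normal. Hence $\tau(a)/a$ is a unit. Its value at the node is $1$, because $\tau$ is trivial on the branch with coordinate $a$. The same holds for $\tau(b)/b$. The product of these two units is $e^{2\pi i\ell}$, so $\ell\in\Z$.
\end{proof}

\section{The case of plane curves through points}\label{sec:severi}

In this section we prove Theorem~\ref{thm:severi}. It follows from the next statement.

\begin{theorem}\label{thm:monodromy}
Let $d=w+s$ with $w,s\ge2$, let $0\le g\le\binom{s-3}2$, and let $n=3d-1+g$. Then a local monodromy group of $A_{d,g}$ surjects onto $(\Z/w\Z)^{2n-8}$.
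\end{theorem}

We first describe a cone of configurations, and then some tropical curves passing through them. The proof is completed in Section~\ref{sec:proof}.

\subsection{The configurations}
Put $M=3s+g-2$, so that $n=M+3w+1$. Note that $M=4$ or $M\ge7$. We name the $n$ points
\[
\underbrace{b_-,\ b_+,\ b_1,\dots,b_w}_{\text{bottom points}},\qquad
\underbrace{m_1,\dots,m_M}_{\text{middle points}},\qquad
\underbrace{c_1,\dots,c_{2w-1}}_{\text{top points}} .
\]
The points $b_1,\dots,b_w,m_1,\dots,m_M$ are called \emph{inner}. For each of the $n$ points $p$, we regard its coordinates $x(p)$ and $y(p)$, as well as $u(p)=x(p)-y(p)$, as linear forms on $\R^{2n}$.

\begin{setting}\label{setting}
We consider the configurations satisfying the following conditions.
\begin{enumerate}
\item The point $b_-$ has the smallest abscissa and $b_+$ has the largest.
\item The points $m_1$, $m_3$ and $m_{M-1}$ lie to the left of all of $b_1,\dots,b_w,c_1,\dots,c_{2w-1}$. The other middle points lie to the right of all of them.
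\item Both $y$ and $u$ increase strictly along $b_1,\dots,b_w$, and along $c_1,\dots,c_{2w-1}$.
\item In the sequence of \emph{levels}
\[
\{b_-,b_+\},\ \{b_1,\dots,b_w\},\ \{m_1\},\ \dots,\ \{m_M\},\ \{c_1,\dots,c_{2w-1}\},
\]
every point is higher than every point of the preceding level by more than $2dX$, where $X=x(b_+)-x(b_-)$.
\end{enumerate}
They form a non-empty open cone. We fix a non-empty open subcone $\sigma$ which is disjoint from $H$, and on which the order of the $n$ abscissas is constant.
\end{setting}

\subsection{Floor diagrams}\label{sec:floors}
Following \cite{BM}, we build tropical curves from floors and elevators. An \emph{elevator} $e$ is a vertical edge, with abscissa $x_e$ and weight $w_e$. A \emph{source} is a downward end, viewed as an elevator of weight $1$. A \emph{floor} is the graph of a function
\begin{equation}\label{eq:floor}
\varphi(x)=\text{const}+\sum_e\epsilon_ew_e\max(x,x_e),\qquad\text{with }\sum_e\epsilon_ew_e=1 .
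\end{equation}
Here $e$ runs over the adjacent elevators. We set $\epsilon_e=1$ if the floor \emph{receives} $e$ from below, and $\epsilon_e=-1$ if it \emph{emits} $e$ upwards. A connected union of $d$ floors and their elevators, with no upward vertical end, is a tropical curve of degree $d$. An elevator may cross floors to which it is not attached.

A point of the configuration \emph{marks} an elevator if it lies on it, which fixes $x_e$. It marks a floor if it lies on it, which fixes the constant in \eqref{eq:floor}. All our floors have slopes at most $d$ in absolute value. Between the abscissas of $b_-$ and $b_+$, a floor therefore stays within vertical distance $dX$ of any point marking it. By condition (4), floors and points of different levels are automatically at heights in the order of their levels. Heights need only be compared inside a level.

\subsubsection*{The cap}
For $i<j$, condition (3) shows that there is a tropical line with $c_i$ on its horizontal end and $c_j$ on its diagonal end. This line is a floor receiving a single elevator. Its vertex has height $y(c_i)$ and abscissa
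\[
h_{ij}=y(c_i)+u(c_j),\qquad x(c_i)<h_{ij}<x(c_j).
\]
The \emph{cap} consists of $w$ floors. These are the $w-1$ lines through the pairs $(c_{2k},c_{2k+1})$, and a floor marked by $c_1$. The latter emits an elevator of weight $1$ to each of these lines, and receives an elevator of weight $w$ marked by $m_M$. It is horizontal at $c_1$, and non-increasing up to the abscissa $x(m_M)$. So it passes below the vertices of the lines, as required. Its height at $x(m_M)$ is
\begin{equation}\label{eq:cap}
y(c_1)-\sum_{k=1}^{w-1}\bigl(x(m_M)-h_{2k,2k+1}\bigr).
\end{equation}

\subsubsection*{The column}
By the hypothesis on $g$, we can fix integers $k_1,\dots,k_s$ with sum $g$ such that
\[
k_1=k_2=k_s=0\qquad\text{and}\qquad 0\le k_j\le s-j-1\quad\text{for }3\le j\le s-1 .
\]
A \emph{column} consists of floors $\Phi_1,\dots,\Phi_s$ and $d$ sources, arranged as follows. The floor $\Phi_j$ emits an elevator $e_j$ of weight $w$, which is received by $\Phi_{j+1}$, or by the cap if $j=s$. It also emits $k_j$ elevators of weight $1$. The floor $\Phi_1$ receives $w+1$ sources. For $j\ge2$, the floor $\Phi_j$ receives $k_j+1$ elevators of weight $1$. They are chosen among the sources and the elevators emitted by lower floors that have not yet been received.

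When we reach $\Phi_j$, there are $s-j+1$ elevators to choose from, and $k_j+1\le s-j$ if $j<s$. Hence columns exist, and \emph{any one source not received by $\Phi_1$ can be reserved for any prescribed floor $\Phi_j$ with $j\ge 2$}. The elevators $e_j$ make the union of a column and the cap connected. This union has degree $d$ and genus $\sum k_j=g$.

\subsubsection*{Markings}
In a \emph{standard marking}, one bottom point $b$, which may be any of them, marks a source not received by $\Phi_1$. We call it the \emph{spare source}. The other $w+1$ bottom points mark the sources of $\Phi_1$. The middle points mark, in this order:
\begin{itemize}
\item $\Phi_1$ and $e_1$;
\item the remaining $s-2$ sources, with the consecutive pair $\Phi_2,e_2$ inserted at any place among them;
\item for $j=3,\dots,s$, the floor $\Phi_j$, followed by the $k_j+1$ elevators that it emits, in any order.
\end{itemize}
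This uses $3s+g-2=M$ points. If the source of $\Phi_2$ is marked before $\Phi_2$, then every elevator is marked between its two extremities. In that case we obtain a tropical curve of degree $d$ and genus $g$ through each configuration in $\sigma$.

\subsection{Proof of Theorems~\ref{thm:monodromy} and~\ref{thm:severi}}\label{sec:proof}
For $\lambda,\lambda'\in\Hom(\Z^{2n},\Z)$, write $\lambda\equiv\lambda'$ if $w$ divides $\lambda(\gamma)-\lambda'(\gamma)$ for every split $\gamma\in\sigma$.

Suppose that in one of our curves, a middle point $m$ marks an elevator of weight $w$ adjacent to a floor $\varphi$. The edge joining $m$ to this floor has length $|y(m)-\varphi(x(m))|/w$. By Lemma~\ref{lem:integral}, we get $y(m)\equiv\varphi(x(m))$. If the floor is marked by $p$, this reads
\begin{equation}\label{eq:relation}
y(m)-y(p)\equiv\sum_e\epsilon_ew_e\bigl(\max(x(m),x_e)-\max(x(p),x_e)\bigr).
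\end{equation}
When $p$ is inner and $e$ is marked by a bottom or middle point, the expression in parentheses is zero or the difference of the abscissas of two inner points.

\begin{lemma}\label{lem:middle}
The forms $x(p)$, for $p$ inner, are all congruent. The forms $y(p)$, for $p$ a middle point, are all congruent.
\end{lemma}

\begin{proof}
Let $2\le k\le M$. We claim that there are a column, a standard marking and an index $k'<k$ with the following two properties. The points $m_k$ and $m_{k'}$ mark, in some order, a floor $\Phi$ and an adjacent elevator of weight $w$. Moreover, either $\Phi=\Phi_1$ or $\Phi$ receives the spare source.

For $k=2$, take $\Phi=\Phi_1$ and give the spare source to $\Phi_2$. For $3\le k\le s+2$, take $\Phi=\Phi_2$, give it the spare source, and insert the pair $\Phi_2,e_2$ so that one of the two is marked by $m_k$. For $k>s+2$, insert this pair after all the sources. Then $m_k$ marks some $\Phi_j$ with $j\ge3$, or an elevator emitted by it, which we may take to be $e_j$. We take $\Phi=\Phi_j$ and reserve the spare source for it. In each case, a floor $\Phi_j$ marked by $m_k$ is paired with $e_{j-1}$, and an elevator $e_j$ marked by $m_k$ is paired with $\Phi_j$. This proves the claim.

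Now write \eqref{eq:relation} for $\Phi$ with each of the two choices $b=b_-$ and $b=b_+$, keeping everything else fixed. Exactly one source of $\Phi$ moves between the far left and the far right. The two right hand sides differ by $\pm(x(m_k)-x(m_{k'}))$, so $x(m_k)\equiv x(m_{k'})$. By induction, all the $x(m_k)$ are congruent.

Next take $k=2$, and compare $b=b_-$ with $b=b_j$, where $1\le j\le w$. Since $x(m_1)<x(b_j)<x(m_2)$, the right hand sides differ by $\pm(x(b_j)-x(m_1))$. This proves the first statement. It implies that the right hand side of \eqref{eq:relation} is congruent to $0$ for each of the floors $\Phi$ above. Hence $y(m_k)\equiv y(m_{k'})$, which gives the second statement.
\end{proof}

\begin{lemma}\label{lem:bottom}
The forms $y(p)$, for $p$ inner, are all congruent.
\end{lemma}

\begin{proof}
We use curves in which $m_3$ marks $\Phi_2$ and $m_4$ marks $e_2$. The next $s-2$ middle points mark the sources received by neither $\Phi_1$ nor $\Phi_2$. The remaining middle points are used as in a standard marking. We complete this in two ways.

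First, let $m_1$ mark $e_1$, and let $m_2$ mark the source of $\Phi_2$. Let $b_w$ mark $\Phi_1$, and let the other bottom points mark its sources. Since $m_1$ lies to the left of $b_1$, the slope of $\Phi_1$ between $x(b_j)$ and $x(b_{j+1})$ is $1+j-w\le0$ for $1\le j<w$. By condition (3), the points $b_1,\dots,b_{w-1}$ lie below $\Phi_1$, as required. Relation \eqref{eq:relation} for $\Phi_1$ and $e_1$, together with Lemma~\ref{lem:middle}, gives $y(m_1)\equiv y(b_w)$.

Second, fix $1\le j<w$ and put
\[
\xi_j=x(b_j)+y(b_{j+1})-y(b_j),\qquad\text{so that}\qquad x(b_j)<\xi_j<x(b_{j+1}).
\]
Replace $\Phi_1$ by a floor which receives two sources, marked by $b_-$ and $b_+$, and emits one elevator of weight $1$ and abscissa $\xi_j$. This floor has slope $1$ just before $\xi_j$ and slope $0$ just after, so we can make it pass through both $b_j$ and $b_{j+1}$. Let $\Phi_2$ receive this elevator and $w$ sources, marked by $m_1$, $m_2$ and the $w-2$ unused bottom points. The degree and the genus are unchanged.

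We have $x(m_3)<\xi_j<x(m_4)$. Relation \eqref{eq:relation} for $\Phi_2$ and $e_2$, together with Lemma~\ref{lem:middle}, gives $\xi_j\equiv x(m_4)\equiv x(b_j)$. Hence $y(b_{j+1})\equiv y(b_j)$.
\end{proof}

\begin{lemma}\label{lem:top}
One has $y(c_i)\equiv y(m_1)$ for $1\le i\le2w-2$, and $u(c_j)\equiv u(m_1)$ for $2\le j\le 2w-1$.
\end{lemma}

\begin{proof}
Take a standard marking with the pair $\Phi_2,e_2$ after all the sources. Since $k_{s-1}=k_s=0$, the points $m_{M-2}$, $m_{M-1}$, $m_M$ mark $e_{s-1}$, $\Phi_s$, $e_s$ respectively.

Let $\pi$ be a set of $w-1$ disjoint pairs $(i,j)$, with $1\le i<j\le2w-1$. One top point is left unpaired. We remove $e_s$ and the cap, and let $\Phi_s$ emit instead $w$ elevators of weight $1$, each received by a line. For $w-1$ of these lines we take the lines through $c_i$ and $c_j$, for $(i,j)\in\pi$. The last elevator is marked by $m_M$, and its line is marked by the unpaired point. The degree and the genus are again unchanged.

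We have $x(m_{M-1})<h_{ij}<x(m_{M-2})$. Relation \eqref{eq:relation} for $\Phi_s$ and $e_{s-1}$, together with Lemma~\ref{lem:middle}, gives
\begin{equation}\label{eq:matching}
\sum_{(i,j)\in\pi}\bigl(y(c_i)+u(c_j)-x(m_1)\bigr)\equiv0 .
\end{equation}
For $1\le i\le2w-3$, choose $\pi$ containing $(i,2w-1)$ and leaving $i+1$ unpaired, and then exchange the roles of $i$ and $i+1$. Subtracting the two relations gives $y(c_i)\equiv y(c_{i+1})$. In the same way, the pairs $(1,j)$ and $(1,j+1)$ give $u(c_j)\equiv u(c_{j+1})$ for $2\le j\le2w-2$.

The $w-1$ terms of \eqref{eq:matching} are therefore congruent to each other. As $w-1$ is invertible modulo $w$, we get $h_{ij}\equiv x(m_1)$ for all $i<j$. Returning to the cap, the form \eqref{eq:cap} is congruent to $y(m_M)$, so $y(c_1)\equiv y(m_M)\equiv y(m_1)$. Finally $u(c_2)=h_{12}-y(c_1)\equiv u(m_1)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:monodromy}]
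By Lemmas~\ref{lem:middle}, \ref{lem:bottom} and~\ref{lem:top}, the following forms are congruent to $0$:
\begin{align*}
&x(p)-x(m_1)\quad\text{and}\quad y(p)-y(m_1)&&\text{for $p\ne m_1$ inner},\\
&y(c_i)-y(m_1)&&\text{for }1\le i\le2w-2,\\
&u(c_j)-u(m_1)&&\text{for }2\le j\le2w-1 .
\end{align*}
Their number is $2(M+w-1)+2(2w-2)=2n-8$. Together with $u(c_1)$, $y(c_{2w-1})$ and the six coordinates of $m_1$, $b_-$ and $b_+$, they form a basis of $\Hom(\Z^{2n},\Z)$. We conclude by Lemma~\ref{lem:torus}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:severi}]
The hypotheses on $d$ and $g$ say that $W\ge2$. Theorem~\ref{thm:monodromy} applies to every $w$ with $2\le w\le W$. If $\ed(A_{d,g}\otimes K')\le2n-8-k$, then Proposition~\ref{prop:lower} shows that $w^k$ divides $[K':K]$ for all these $w$. Hence so does $\lcm(1,\dots,W)^k$. Taking $K'=K$ gives $\ed(A_{d,g})\ge2n-8$, and Lemma~\ref{lem:upper} gives the opposite inequality.
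\end{proof}

\section{The case of Steiner's conics}\label{sec:steiner}

\subsection{Degeneration to five flags}
For $i=1,\dots,5$, let $(x_i,y_i,z_i)$ be a generic basis of linear forms on $\C^3$. Let $\kappa$ be the field generated by the $45$ coefficients of these forms. Let $p_i$ be the vector on which $(x_i,y_i,z_i)$ takes the value $(0,0,1)$, and let $\ell_i$ be the line $y_i=0$. The pairs $(p_i,\ell_i)$ are five generic flags in $\P^2$. We set $a_{ij}=y_i(p_j)$.

\begin{lemma}\label{lem:coordinates}
One can write $\kappa=\C(s_1,\dots,s_{45})$, where the $s_k$ include the twelve elements $a_{ij}$ with $i\le3$ and $j\ne i$, as well as $a_{41},a_{42},a_{51},a_{52}$.
\end{lemma}

\begin{proof}
Start with the nine coefficients of $y_1,y_2,y_3$. The twelve elements $a_{ij}$ are the non-zero coordinates of the $p_j$ in this basis. For $i=4,5$, the form $y_i$ vanishes at $p_i$, and is determined by its values at $p_1$ and $p_2$. Finally, each $x_i$ and each $z_i$ varies in an affine plane, which accounts for twenty more coordinates.
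\end{proof}

We embed $\kappa$ in $F_{45}$ by means of these coordinates, and put
\[
F=F_{45}((\varepsilon_1))((\delta_1))\cdots((\varepsilon_5))((\delta_5))\cong F_{55}.
\]
The five conics
\[
Q_i=\varepsilon_ix_i^2+y_i^2+\varepsilon_i\delta_iz_i^2
\]
are generic, so they define an embedding $K\subset F$. Let $E$ be the splitting field of $A_{\St}\otimes_KF$. In the rest of this section, units and reductions refer to the henselian valuation of $F$ with residue field $F_{45}$, and to its extension to an algebraic closure.

Let $C$ be a smooth conic, written as a symmetric matrix in the basis $(x_i,y_i,z_i)$, and let $C^*$ be the adjugate matrix. Dropping the index $i$, we have
\[
\det(TC+Q)=DT^3+LT^2+\varepsilon PT+\varepsilon^2\delta,
\]
where
\[
D=\det C,\qquad L=C^*_{yy}+\varepsilon C^*_{xx}+\varepsilon\delta C^*_{zz},\qquad P=C_{zz}+\delta C_{xx}+\varepsilon\delta C_{yy}.
\]
Two smooth conics $C$ and $Q$ are tangent exactly when this cubic has a multiple root. After dividing its discriminant by $\varepsilon^2$, the condition becomes
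\begin{equation}\label{eq:tact}
L^2P^2-4\varepsilon DP^3-4\delta L^3+18\varepsilon\delta DLP-27\varepsilon^2\delta^2D^2=0 .
\end{equation}
This equation reduces to $L^2P^2=0$. The reduction of $P_i$ vanishes when the conic passes through $p_i$, and that of $L_i$ vanishes when it is tangent to $\ell_i$.

For $J\subset\{1,\dots,5\}$, a \emph{$J$-conic} is a smooth conic over the algebraic closure of $\kappa$ which is tangent to $\ell_i$ for $i\in J$, and passes through $p_i$ for $i\notin J$. It is classical that the number of $J$-conics is $1,2,4,4,2,1$ for $|J|=0,\dots,5$. A $J$-conic does not pass through $p_i$ for $i\in J$, and is not tangent to $\ell_i$ for $i\notin J$. Indeed, it is determined by one member of each flag, and the other member is generic subject to incidence.

\begin{lemma}\label{lem:lift}
Every $J$-conic $C_0$ is the reduction of a conic defined over $E$ and tangent to $Q_1,\dots,Q_5$.
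\end{lemma}

\begin{proof}
Let $V$ be the valuation ring of the algebraic closure of $F$. The five equations \eqref{eq:tact} define a subscheme $Z\subset\P^5_V$. By the preceding discussion, $C_0$ is an isolated point of its special fiber. Near this point $Z$ is a relative complete intersection, hence it is flat and quasi-finite over $V$. As $V$ is henselian, the local ring of $Z$ at $C_0$ is finite and flat over $V$. Any point of its generic fiber is a conic reducing to $C_0$. This conic is smooth because $C_0$ is. It is therefore a solution of Steiner's problem, and so it is defined over $E$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:steiner}}
By Lemma~\ref{lem:upper} and Proposition~\ref{prop:lower}, it suffices to show that the Galois group of $E/F$ surjects onto $(\Z/2\Z)^{17}$. The group $F^*/F^{*2}$ has the $55$ variables as a basis. We exhibit $17$ independent elements of it which become squares in $E$.

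Apply Lemma~\ref{lem:lift} to the conic through $p_1,\dots,p_5$, which is defined over $\kappa$. Normalize the matrix of the lift so that it reduces to a non-zero matrix with entries in $\kappa$. For each $i$, the element $L$ is then a unit, and \eqref{eq:tact} reads
\[
P^2\,(L^2-4\varepsilon DP)=\delta\,(4L^3-18\varepsilon DLP+27\varepsilon^2\delta D^2).
\]
Both expressions in parentheses are units with reduction in $\kappa^*$. By Hensel's lemma, there is $\theta_i\in\kappa^*$ such that $\theta_i\delta_i$ is a square in $E$.

Apply the lemma in the same way to the conic tangent to $\ell_1,\dots,\ell_5$. Now $P$ and $D$ are units, and \eqref{eq:tact} reads
\[
L^2\,(P^2-4\delta L)=\varepsilon D\,(4P^3-18\delta LP+27\varepsilon\delta^2D).
\]
So there is $\theta_i'\in\kappa^*$ such that $\theta'_i\varepsilon_i$ is a square in $E$.

Finally, let $i,j,k,l$ be distinct, and take an $\{i,j\}$-conic. By Lemma~\ref{lem:lift}, it is defined over the residue field of $E$. As in \eqref{eq:chord}, its equation is $y_iy_j=\alpha q^2$, where $\alpha$ is a scalar and $q=0$ is the line through the two points of tangency. Both $\alpha$ and $q$ can be taken over this residue field. Evaluating at $p_k$ and $p_l$, we find
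\[
[ij|kl]:=a_{ik}a_{jk}a_{il}a_{jl}=\bigl(\alpha\,q(p_k)q(p_l)\bigr)^2 .
\]
By Hensel's lemma, $[ij|kl]$ is a square in $E$. The seven elements in the first row of the following table are monomials in the variables of Lemma~\ref{lem:coordinates}. Each of them contains the variable written below it to the first power, and this variable occurs in none of the other six.
\[
\begin{array}{|c|c|c|c|c|c|c|}
\hline
{[12|45]}&{[13|45]}&{[12|34]}&{[13|24]}&{[23|14]}&{[34|12]}&{[35|12]}\\
\hline
a_{25}&a_{35}&a_{13}&a_{12}&a_{21}&a_{41}&a_{51}\\
\hline
\end{array}
\]
These seven elements and the ten elements $\theta_i\delta_i$ and $\theta_i'\varepsilon_i$ are therefore independent in $F^*/F^{*2}$. Hence $E$ contains an extension of $F$ with Galois group $(\Z/2\Z)^{17}$. \hfill$\square$

\end{document}
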